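\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\dfn}[1]{\textcolor{blue}{\emph{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\PP}{\mathcal{PP}}
\newcommand{\Prom}{\mathrm{Pr}}
\newcommand{\dv}{\operatorname{div}}

\title[Cyclic Sieving for Positive Varieties]{Cyclic Sieving for Positive Varieties \\ via Residues and Real Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
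We prove that total positivity forces cyclic sieving. Suppose that a real variety has a logarithmic volume form without zeros and a totally positive part. Then every finite group of symmetries acts on the sections of a line bundle by a permutation representation, and the permutations are given by an explicit generalization of promotion. We assume no cluster structure, canonical basis, or homogeneity. The proof uses Deligne's mixed Hodge theory to find a basis, and an intersection number with the positive part to show that it is permuted without signs. In particular, the universally Laurent polynomials of any periodic, subtraction-free, volume-preserving recurrence carry a cyclic sieving phenomenon.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $\Gamma$ be a finite set with an action of a cyclic group $\langle c\rangle$ of order $N$, and let $\zeta=e^{2\pi\sqrt{-1}/N}$. A polynomial $f(q)$ exhibits the \dfn{cyclic sieving phenomenon} (CSP) for this action if $c^k$ has exactly $f(\zeta^k)$ fixed points for every $k$~\cite{RSW}. A standard way to obtain a CSP is to find a representation of $\langle c\rangle$ with a computable character, and then to find a basis which $c$ permutes. The second step is usually the hard one.

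Rhoades~\cite{Rhoades} took this step for promotion of plane partitions, using the dual canonical basis of the coordinate ring of the Grassmannian. Shen and Weng~\cite{ShenWeng} gave another proof with the theta basis of Gross, Hacking, Keel, and Kontsevich~\cite{GHKK}. Hopkins, Kim, and Pfannerer~\cite{HKP} treated staircase plane partitions of height two, using a basis for quadratic functions on the space of electrical networks. In each case the variety has a totally positive part which is preserved by the cyclic symmetry, and in each case the basis comes from a theory special to the situation. In~\cite[\S5.3]{HKP} it is suggested that an unexplained link between total positivity and cyclic symmetry lies behind these arguments. Here we show that positivity, together with a volume form, already implies the existence of a permuted basis.

We first say what we mean by positivity. Unless stated otherwise, varieties are quasi-projective, geometrically irreducible, and defined over $\R$. Let $X$ be smooth of dimension $d\geq1$, not necessarily projective. A rational $d$-form $\Omega$ is \dfn{logarithmic} if it has at most simple poles on every smooth variety birational to $X$. A \dfn{corner} of $\Omega$ consists of a real point $y$ on a smooth variety birational to $X$, local coordinates $z_1,\dots,z_d\in\R(X)$ at $y$ such that
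\begin{equation}\label{eq:corner}
\Omega=\rho\cdot d\log z_1\wedge\dots\wedge d\log z_d\qquad\text{with $\rho$ a unit at $y$,}
\end{equation}
and positive weights $w_1,\dots,w_d$ which are linearly independent over $\Q$. A corner defines a valuation $v$, whose value on a function regular at $y$ is the least weight $\sum_i\alpha_iw_i$ of a monomial $z^\alpha$ in its Taylor series. We denote the corner by $v$ as well. The \dfn{orthants} at $v$ are the $2^d$ germs of real arcs
\[
(z_1,\dots,z_d)=(\pm t^{w_1},\dots,\pm t^{w_d}),\qquad t\to0^+.
\]

\begin{definition}\label{def:positive}
A \dfn{positive variety} is a triple $(X,\Omega,X_{>0})$, where $X$ is smooth and:
\begin{itemize}
\item $\Omega$ is a real logarithmic $d$-form with no zeros on $X$; we write $D$ for its divisor of poles and set $U:=X\setminus D$;
\item $X_{>0}$ is a union of connected components of $U(\R)$, and there is a corner at which exactly one orthant lies in $X_{>0}$.
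\end{itemize}
\end{definition}

The model is a toric variety with its positive orthant. Grassmannians and spaces of electrical networks are also positive varieties, as we check in Section~\ref{sec:examples}. The definition is close to that of a positive geometry~\cite{ABL} whose canonical form has no zeros. A normal projective variety is handled by passing to its smooth locus.

Let $L$ be a real line bundle on $X$ such that $V:=H^0(X,L)$ is finite-dimensional, and suppose that $L$ is oriented over $X_{>0}$, so that it makes sense for a section to be positive there. A \dfn{symmetry} is a real automorphism of $(X,L)$ which preserves $X_{>0}$, the orientation, and the line spanned by $\Omega$. Fix a nonzero rational section $s_0$ of $L$. For a corner $v$, put $v(s):=v(s/s_0)$ and
\[
\Gamma_v:=\{v(s): 0\neq s\in V\}.
\]
This is the set of leading monomials of sections, and $\#\Gamma_v=\dim V$. For a symmetry $g$ we define \dfn{promotion} $\Prom_g\colon\Gamma_v\to\Gamma_v$ by
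\begin{equation}\label{eq:promotion}
\Prom_g(a):=\max\{v(gs): s\in V,\ v(s)=a\}.
\end{equation}
In other words, $\Prom_g$ is the permutation in the Bruhat decomposition of $g$ with respect to the flag that $v$ defines in $V$. It can be computed by Gaussian elimination.

In general a matrix and its Bruhat permutation have neither the same order nor the same trace. Our main theorem says that on a positive variety they do.

\begin{thm}\label{thm:main}
Let $G$ be a finite group of symmetries of a positive variety with a line bundle $L$ as above, and let $v$ be a corner. Then $V$ has a basis $\{\theta_a\}_{a\in\Gamma_v}$ such that:
\begin{enumerate}
\item $v(\theta_a)=a$, and the $\theta_a$ have pairwise distinct values at every corner;
\item each $\theta_a$ is positive on every orthant that lies in $X_{>0}$;
\item $g\theta_a=\theta_{\Prom_g(a)}$ for all $g\in G$ and $a\in\Gamma_v$.
\end{enumerate}
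In particular, $g\mapsto\Prom_g$ is an action of $G$ on $\Gamma_v$, and
\[
\operatorname{tr}(g\mid V)=\#\{a\in\Gamma_v:\Prom_g(a)=a\}.
\]
\end{thm}

Thus, if a symmetry $c$ of order $N$ has eigenvalues $\zeta^{e_1},\dots,\zeta^{e_r}$ on $V$, then $\Prom_c$ exhibits cyclic sieving with the polynomial $\sum_iq^{e_i}$. When $X$ is projective, this holds in every degree of the homogeneous coordinate ring. When $X$ is a flag variety and $c$ lies in the group acting on it, the sieving polynomial is a specialization of a Weyl character.

The following consequence can be stated without any geometry. A rational function is \dfn{subtraction-free} if it is a quotient of nonzero polynomials with nonnegative real coefficients.

\begin{thm}\label{thm:laurent}
Let $G$ be a finite group of birational transformations of the torus $\Gm^d$, each of which has subtraction-free components and preserves $\bigwedge_id\log x_i$ up to sign. For a lattice polytope $\Delta$, let $V_\Delta$ be the space of all $f\in\R(x_1,\dots,x_d)$ such that $f\circ g$ is a Laurent polynomial supported in $\Delta$ for every $g\in G$. Then $V_\Delta$ has a basis permuted by $G$, and $G$ acts on the leading monomials of $V_\Delta$ by the rule~\eqref{eq:promotion}.
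\end{thm}

This applies to every periodic composition of relabelings and mutations $x_i\mapsto E/x_i$, where $E$ is a subtraction-free function of the other variables. So it covers all periodic mutation sequences in cluster algebras, with no hypothesis on the quiver, and in Laurent phenomenon algebras~\cite{LP} with positive exchange polynomials. It also covers birational rowmotion on every poset for which that map is periodic.

Let us describe the proof of Theorem~\ref{thm:main}. Around each corner $v$ there is a small compact torus $T_v$. We call a section $\theta$ \dfn{extremal} if these tori all become homologous, up to scalars, in the complement of the zeros of $\theta$. Deligne's theory of logarithmic forms shows that $V$ has a basis of extremal sections, which is canonical up to triangular changes. Hence $G$ acts by permutations with signs, and it remains to remove the signs. The zeros of $\theta$ cut $X_{>0}$ into regions. Each region is a cycle, and its intersection number with $T_v$ counts the orthants at $v$ that it contains. So a region which reaches one corner reaches all of them, and an extremal section has the same sign at every corner.

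Bases with property (1) are called valuatively independent. For an ample line bundle on a projective log Calabi--Yau pair their existence is a theorem of Blum and Liu~\cite[Theorem~1.2]{BlumLiu}, which extends the cluster case~\cite{CMMM}. We give a different proof, because we need the description by tori. As far as we know, (2) and (3) are new in this generality, and they are the substance of the theorem. For cluster varieties with a theta basis, statements of this kind follow from~\cite{GHKK}. Our use of residues at corners is close to that of Brown and Dupont~\cite{BrownDupont}, and bijections of the form~\eqref{eq:promotion} were studied by Berenstein and Grigoriev~\cite{BG}.

Section~\ref{sec:background} collects the facts we need about corners and periods. We construct extremal sections in Section~\ref{sec:extremal}, and we determine their signs and prove Theorem~\ref{thm:main} in Section~\ref{sec:signs}. In Section~\ref{sec:examples} we prove Theorem~\ref{thm:laurent} and illustrate how to recognize $\Prom_g$ as a product of toggles. Section~\ref{sec:future} lists some open questions.

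\begin{remark}
Both conditions in Definition~\ref{def:positive} are needed. The canonical form of a regular pentagon in $\mathbb{P}^2$ vanishes on a conic, and the rotation of the pentagon has irrational trace on linear forms. The form $dx\wedge dy/(xy-1)$ has no zeros on $\mathbb{P}^2$, but the region $xy<1$ contains two orthants at each of the two points where the hyperbola meets the line at infinity. The map $(x,y)\mapsto(-x,-y)$ preserves this region and has trace $-1$ on the span of $1,x,y$.
\end{remark}

\section{Geometric background} \label{sec:background}

Until the end of Section~\ref{sec:signs} we fix $(X,\Omega,X_{>0})$, $L$, and $V$ as in the introduction. Homology and cohomology have complex coefficients.

\subsection{Corners and their tori}

Let $v$ be a corner. For small $t>0$, define a real $d$-dimensional torus near $y$ by
\[
T_v(t):=\{\,|z_1|=t^{w_1},\ \dots,\ |z_d|=t^{w_d}\,\}.
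\]
We may replace the $z_i$ by any other basis of the lattice of Laurent monomials, provided that all of its members have positive weight and the old $z_i$ are monomials in the new ones with nonnegative exponents. This gives a corner on a toric modification, with the same valuation, the same orthants, and the same tori. We call it a \dfn{refinement} of $v$.

\begin{lemma}\label{lem:monomial}
For each nonzero $f\in\C(X)$, there is a refinement of $v$ in which $f$ is a Laurent monomial times a unit.
\end{lemma}

\begin{proof}
Treating numerator and denominator in turn, we may assume that $f$ is regular at $y$. Among the monomials in its Taylor series, finitely many are minimal under divisibility, and exactly one, say $z^\alpha$, has least weight. Choose a unimodular subdivision of $\R^d_{\geq0}$ that refines the normal fan of the Newton polyhedron of $f$. The vector $w$ lies on no rational hyperplane, so it is interior to a maximal cone. In the chart of that cone, $f/z^\alpha$ is a unit at the origin.
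\end{proof}

It follows that $f=\kappa z^\alpha(1+o(1))$ uniformly on $T_v(t)$ as $t\to0$, for some constant $\kappa\neq0$. When $v(f)\geq0$, the function $f$ therefore has a limit along these tori. We denote it by $f(v)$; it is zero exactly when $v(f)>0$.

Let $M\subseteq X$ be a dense Zariski open set. Apply Lemma~\ref{lem:monomial} to a function that vanishes, near $y$, wherever the birational map to $M$ fails to be an open embedding. After this refinement, a punctured polydisc $\{0<|z_i|<\epsilon\text{ for all }i\}$ is embedded in $M(\C)$. So the tori $T_v(t)$ define a class
\[
T_v\in H_d(M(\C)),
\]
which we orient by the arguments of the $z_i$. Likewise, each orthant at $v$ lies in a well-defined connected component of $M(\R)$.

\subsection{Periods}

If the form $f\Omega$ is regular on $M$ and $v(f)\geq0$, then letting $t\to0$ in~\eqref{eq:corner} gives
\begin{equation}\label{eq:period}
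\int_{T_v}f\Omega=(2\pi\sqrt{-1})^d\,\rho(y)\,f(v).
\end{equation}
Taking $f=1$, we see that $T_v\neq0$ whenever $M\subseteq U$.

We use the following part of mixed Hodge theory.

\begin{thm}[{Deligne~\cite[\S3.2]{Deligne}}]\label{thm:deligne}
Let $M$ be a smooth complex variety of dimension $d$, and let $\overline M$ be a smooth projective compactification with simple normal crossing boundary. Let $\mathsf F$ and $\mathsf W$ be the Hodge and weight filtrations on $H^d(M)$.
\begin{enumerate}
\item $\mathsf F^d$ consists of the classes of the logarithmic $d$-forms that are regular on $M$.
\item $H^d(M)=\mathsf F^d+\mathsf W_{2d-1}$, because the top weight quotient is of type $(d,d)$.
\item A class in $\mathsf W_{2d-1}$ vanishes on the small torus around any point where $d$ boundary components meet.
\item Restriction to a dense open subset preserves $\mathsf W$.
\end{enumerate}
\end{thm}

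\begin{lemma}\label{lem:logforms}
Let $M\subseteq X$ be a dense open set and let $\xi\in H^d(M(\C))$. Then there is a complex logarithmic form $\eta$, regular on $M$, such that
\[
\int_{T_v}\eta=\langle\xi,T_v\rangle\qquad\text{and}\qquad v(\eta/\Omega)\geq0
\]
for every corner $v$.
\end{lemma}

\begin{proof}
Write $\xi=[\eta]+\xi'$ with $\eta$ logarithmic and $\xi'\in\mathsf W_{2d-1}$. Fix a corner $v$. After a refinement, there is a Zariski neighborhood $Y$ of $y$ on which $z_1\cdots z_d=0$ is a simple normal crossing divisor whose complement $M'$ is an open subset of $M$. By resolution of singularities, $Y$ is contained in a simple normal crossing compactification of $M'$. Parts (4) and (3) of Theorem~\ref{thm:deligne} give $\langle\xi',T_v\rangle=0$, which is the first claim.

For the second claim we may assume $\eta\neq0$. After a further refinement, $\eta/\Omega$ is a unit times a Laurent monomial. Since $\eta$ has at most a simple pole along each $z_i=0$, the exponents of this monomial are nonnegative.
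\end{proof}

\section{Extremal sections} \label{sec:extremal}

For a nonzero section $\theta\in V$, set $U_\theta:=U\setminus\{\theta=0\}$.

\begin{definition}
The section $\theta$ is \dfn{extremal} if the classes $T_v\in H_d(U_\theta(\C))$, as $v$ ranges over all corners, span a one-dimensional space.
\end{definition}

\begin{example}
If $U$ is a torus, then the tori belonging to different vertices of the Newton polytope of a Laurent polynomial are linearly independent in the complement of its zeros (cf.~\cite{FPT}). So the extremal sections are the monomials.
\end{example}

\begin{prop}\label{prop:exist}
For every corner $v$ and every $a\in\Gamma_v$, there is an extremal section $\theta$ with $v(\theta)=a$.
\end{prop}

\begin{proof}
For a nonzero $\theta\in V$, consider the subspace
\[
V_\theta:=\{s\in V: u(s)\geq u(\theta)\text{ for every corner }u\}.
\]
Among the sections with $v(\theta)=a$, choose one for which $\dim V_\theta$ is least. Suppose that $\theta$ is not extremal. Then there is a corner $v'$ such that $T_v$ and $T_{v'}$ are linearly independent in $H_d(U_\theta(\C))$. Choose a cohomology class which vanishes on $T_{v'}$ but not on $T_v$. By Lemma~\ref{lem:logforms} and~\eqref{eq:period}, after rescaling we obtain a logarithmic form $h\Omega$, regular on $U_\theta$, with
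\[
h(v)=1,\qquad h(v')=0,\qquad u(h)\geq0\text{ for every corner }u.
\]
All of these properties are preserved by complex conjugation. So we may replace $h$ by $(h+\bar h)/2$ and assume that $h\in\R(X)$.

We claim that $s:=h\theta$ belongs to $V$. Since $X$ is smooth, it is enough to check regularity along each prime divisor $E$ of $X$. If $E\subseteq D$, then $\Omega$ has a pole along $E$ and $h\Omega$ has at most a simple pole, so $h$ is regular along $E$. If $E\not\subseteq D$, then $\Omega$ has neither a zero nor a pole along $E$. In this case $h$ has at most a simple pole along $E$, and it has one only if $\theta$ vanishes there. This proves the claim.

Now $v(s)=a$ and $V_s\subseteq V_\theta$. But $v'(s)>v'(\theta)$, so $\theta\notin V_s$. This contradicts the choice of $\theta$.
\end{proof}

\begin{prop}\label{prop:max}
Let $\theta$ be extremal, and suppose that $s\in V$ satisfies $v(s)=v(\theta)$ at some corner $v$. Then $v'(s)\leq v'(\theta)$ at every corner $v'$.
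\end{prop}

\begin{proof}
The form $(s/\theta)\Omega$ is regular on $U_\theta$. By~\eqref{eq:period} its integral over $T_v$ is nonzero. The class $T_{v'}$ is a nonzero multiple of $T_v$, so the integral over $T_{v'}$ is also nonzero. If $v'(s/\theta)$ were positive, this integral would vanish by~\eqref{eq:period}.
\end{proof}

We call two sections \dfn{equivalent} if they have the same value at every corner. Let $\mathcal B$ be the set of equivalence classes of extremal sections.

\begin{cor}\label{cor:basis}
For every corner $v$, the map $[\theta]\mapsto v(\theta)$ is a bijection $\mathcal B\to\Gamma_v$. Any system of sections equivalent to the members of $\mathcal B$, one for each class, is a basis of $V$ with pairwise distinct values at every corner.
\end{cor}

\begin{proof}
The map is surjective by Proposition~\ref{prop:exist}. If two extremal sections have the same value at $v$, then Proposition~\ref{prop:max}, applied in both directions, shows that they are equivalent. So the map is injective. Sections with distinct values at $v$ are linearly independent. They span $V$ once they attain every value in $\Gamma_v$, as one sees by repeatedly cancelling leading terms.
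\end{proof}

\section{Signs on the positive part} \label{sec:signs}

We have not yet used $X_{>0}$. Let $\theta\in V$ be nonzero, and let $C$ be a connected component of $U_\theta(\R)$. It is a closed submanifold of $U_\theta(\C)$ of real dimension $d$, and the nowhere vanishing real form $\Omega$ orients it. Although $C$ need not be compact, it has a well-defined intersection number with compact $d$-cycles. This gives a linear functional $T\mapsto C\cdot T$ on $H_d(U_\theta(\C))$.

\begin{lemma}\label{lem:intersection}
For every corner $v$, the absolute value of $C\cdot T_v$ is the number of orthants at $v$ that lie in $C$.
\end{lemma}

\begin{proof}
The real points of $T_v(t)$ are the $2^d$ points $z_i=\pm t^{w_i}$, one on each orthant. Near any of them write $\log z_i=r_i+\sqrt{-1}\,\phi_i$. The real locus is given by setting the $\phi_i$ constant, and by~\eqref{eq:corner} it is oriented by $\rho\,dr_1\wedge\dots\wedge dr_d$. The torus is given by setting the $r_i$ constant, and it is oriented by $d\phi_1\wedge\dots\wedge d\phi_d$. So each intersection is transverse. Its sign depends only on $d$ and on the sign of $\rho(y)$, and hence is the same at all $2^d$ points.
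\end{proof}

\begin{thm}\label{thm:signs}
Let $\theta$ be extremal. Then all orthants that lie in $X_{>0}$, at all corners, lie in a single connected component of $U_\theta(\R)$. In particular, $\theta$ has the same sign on all of them. Moreover, every corner has at least one orthant in $X_{>0}$.
\end{thm}

\begin{proof}
Let $v_0$ be a corner at which exactly one orthant lies in $X_{>0}$, and let $C_0$ be the component of $U_\theta(\R)$ that contains this orthant. Since $X_{>0}$ is open and closed in $U(\R)$, every component of $U_\theta(\R)$ is contained in $X_{>0}$ or disjoint from it.

Let $v$ be any corner. As $\theta$ is extremal, $T_v$ is a nonzero multiple of $T_{v_0}$. By Lemma~\ref{lem:intersection}, a component of $U_\theta(\R)$ therefore contains an orthant at $v$ if and only if it contains one at $v_0$. Among the components contained in $X_{>0}$, this is the case for $C_0$ and for no other.
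\end{proof}

We call an extremal section \dfn{positive} if it is positive on the orthants that lie in $X_{>0}$. By Theorem~\ref{thm:signs}, every class in $\mathcal B$ contains a positive section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A symmetry $g$ takes corners to corners and restricts to an isomorphism $U_\theta\to U_{g\theta}$. So it preserves extremality, equivalence, and positivity. In particular, $G$ acts on $\mathcal B$.

Choose a class in each $G$-orbit, and a positive extremal section $\theta$ in that class. Let $H\subseteq G$ be the stabilizer of the class, and set
\[
\tilde\theta:=\sum_{h\in H}h\theta.
\]
Let $u$ be any corner and let $h\in H$. Since $h\theta$ is equivalent to $\theta$, the limit $(h\theta/\theta)(u)$ is nonzero. It can be computed along an orthant at $u$ that lies in $X_{>0}$, where both $h\theta$ and $\theta$ are positive. So this limit is positive. It follows that $(\tilde\theta/\theta)(u)>0$. Hence $\tilde\theta$ is equivalent to $\theta$, and it is positive on every orthant in $X_{>0}$.

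The section $\tilde\theta$ is fixed by $H$, so its $G$-translates consist of exactly one section for each class in the orbit. Taking all orbits together and applying Corollary~\ref{cor:basis}, we obtain a basis $\{\theta_a\}_{a\in\Gamma_v}$ which satisfies (1) and (2) and is permuted by $G$.

It remains to identify the permutation. Suppose that $s=\sum_b\lambda_b\theta_b$ has $v(s)=a$. Then $\lambda_a\neq0$. The sections $g\theta_b$ have distinct values at $v$, so
\[
v(gs)=\min\{v(g\theta_b):\lambda_b\neq0\}\leq v(g\theta_a),
\]
with equality for $s=\theta_a$. Thus $v(g\theta_a)=\Prom_g(a)$, which is (3).
\end{proof}

\section{Examples} \label{sec:examples}

\subsection{Subtraction-free maps}

Write $\Omega_0:=\bigwedge_id\log x_i$. This form is logarithmic, and any real weights on the $x_i$ that are linearly independent over $\Q$ define a corner of it: invert the variables of negative weight and take $y$ to be the origin.

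\begin{proof}[Proof of Theorem~\ref{thm:laurent}]
Choose a smooth projective toric variety $Z$ and a toric divisor $B$ such that $H^0(Z,B)$ is the space of Laurent polynomials supported in $\Delta$. Let $Y$ be a $G$-equivariant resolution of the closure of $\{(gx)_{g\in G}\}$ in $Z^G$. The projections $\pi_g\colon Y\to Z$ are birational morphisms, and $\pi_g=g\circ\pi_1$ as rational maps. Let $X_g\subseteq Y$ be the open set on which $\pi_g$ is a local isomorphism. It maps isomorphically onto the complement of a subset of codimension at least two in $Z$. The union $X:=\bigcup_gX_g$ is smooth and $G$-stable.

The form $\Omega:=\pi_1^*\Omega_0=\pm\pi_g^*\Omega_0$ has no zeros on $X$, and $U\cap X_g$ is the part of $X_g$ lying over the torus. Put
\[
X_{>0}:=X(\R)\cap\pi_1^{-1}(\R_{>0}^d).
\]
Both $g$ and $g^{-1}$ are regular on $\R_{>0}^d$ and preserve it. So we may replace $\pi_1$ by any $\pi_g$ in this formula. Consequently $X_{>0}$ is $G$-stable, and it is open and closed in each $(U\cap X_g)(\R)$, hence in $U(\R)$. At a corner given by the coordinates $x_i$, it contains exactly one orthant. Thus $(X,\Omega,X_{>0})$ is a positive variety.

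A function $f$ lies in $V_\Delta$ if and only if $\dv(f\circ\pi_1)+\pi_g^*B\geq0$ on $X_g$ for every $g$. Let $B_X$ be the divisor on $X$ whose coefficient along a prime divisor $E$ is the least coefficient of $E$ in $\pi_g^*B$, over those $g$ for which $E$ meets $X_g$. Then $B_X$ is $G$-invariant and supported on $D$, and $V_\Delta=H^0(X,B_X)$. The rational section $1$ orients $\mathcal O(B_X)$ over $X_{>0}$ in a $G$-invariant way. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Positive charts}

Totally positive parts usually come with parametrizations. In that case Definition~\ref{def:positive} can be checked by a degree count.

\begin{lemma}\label{lem:chart}
Let $X$ be smooth and projective. Let $\varphi\colon\Gm^d\dashrightarrow X$ be a real birational map which is regular and injective on $\R_{>0}^d$, and set $X_{>0}:=\varphi(\R^d_{>0})$. Suppose that a section $F$ of $-K_X$ vanishes on the boundary of $X_{>0}$ and nowhere on $X_{>0}$. Then $\Omega:=\varphi_*\Omega_0$ has divisor $-\dv F$, and $(X,\Omega,X_{>0})$ is a positive variety. Every real automorphism of $X$ that preserves $X_{>0}$ preserves the line spanned by $\Omega$.
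\end{lemma}

\begin{proof}
By invariance of domain, $X_{>0}$ is open in $X(\R)$ and $\varphi$ restricts to a homeomorphism onto it. Let $E$ be a component of the polar divisor of $\Omega$. Every divisor over a torus along which $\Omega_0$ has a pole is toric. So in suitable monomial coordinates, $\varphi$ identifies the divisor $x_1=0$ birationally with $E$. The points $(0,x_2,\dots,x_d)$ with all other $x_i>0$ are Zariski dense in this divisor, and where $\varphi$ is defined it sends them to the boundary of $X_{>0}$. Therefore $F$ vanishes on $E$.

Since the poles of $\Omega$ are simple, the divisor $\dv\Omega+\dv F$ is effective. It is also linearly equivalent to zero, so it is zero. Thus $\Omega$ has no zeros, and $X_{>0}$ is open and closed in $U(\R)$. Because $\varphi$ is birational, only the positive orthant at the origin lies in $X_{>0}$. Finally, we have shown that $D$ is the Zariski closure of the boundary of $X_{>0}$, and $D$ determines $\Omega$ up to a scalar.
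\end{proof}

\begin{example}
For the Grassmannian $\mathrm{Gr}(k,n)$, let $\varphi$ be Postnikov's parametrization~\cite{Postnikov} of the top cell, which is birational~\cite{MullerSpeyer}. Let $F$ be the product of the $n$ cyclically consecutive Pl\"ucker coordinates. Lemma~\ref{lem:chart} applies, and the signed cyclic shift is a symmetry.
\end{example}

\subsection{Recognizing promotion}

Theorem~\ref{thm:main} does not say that $\Prom_g$ is a familiar map. We give a criterion which reduces this question to degree one.

For two corners $v,v'$, define the \dfn{transition map} $\Gamma_v\to\Gamma_{v'}$ by
\[
a\mapsto\max\{v'(s):v(s)=a\}.
\]
As at the end of the proof of Theorem~\ref{thm:main}, it sends $v(s)$ to $v'(s)$ for each member $s$ of any basis whose values are distinct at both corners. By Theorem~\ref{thm:main}(1), one basis works for all corners at once, so transition maps compose. The map $\Prom_g$ is the transition from $v$ to $s\mapsto v(gs)$, which is a corner up to an additive constant.

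Let $P$ be a finite poset, and let $\PP^m(P)$ be the set of order-preserving maps $P\to\{0,\dots,m\}$. The \dfn{toggle} at $x\in P$ replaces $\pi(x)$ by
\[
\max_{x'\lessdot x}\pi(x')+\min_{x'\gtrdot x}\pi(x')-\pi(x),
\]
where an empty maximum is $0$ and an empty minimum is $m$. Suppose that $\dim H^0(X,L^m)=\#\PP^m(P)$ for all $m$, and fix a basis $\{p_\sigma\}$ of $H^0(X,L)$. A \dfn{Hibi corner} is a corner $v$ together with a bijection $\sigma\mapsto\lambda_\sigma\in\PP^1(P)$ such that
\[
v(p_\sigma)=\mathrm{const}+\sum_{x\in P}\omega_x\lambda_\sigma(x)
\]
for some reals $\omega_x$ that are linearly independent over $\Q$. Every $\pi\in\PP^m(P)$ is uniquely a sum $\lambda_{\sigma_1}+\dots+\lambda_{\sigma_m}$ with $\lambda_{\sigma_1}\geq\dots\geq\lambda_{\sigma_m}$. The monomials $p_\pi:=p_{\sigma_1}\cdots p_{\sigma_m}$ have distinct values at $v$. So they form a basis of $H^0(X,L^m)$, and they identify its set of values with $\PP^m(P)$.

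\begin{lemma}\label{lem:toggle}
Let $\tau$ be a product of toggles at distinct, pairwise incomparable elements of $P$. If $(v,\lambda)$ and $(v',\lambda')$ are Hibi corners with $\lambda'_\sigma=\tau(\lambda_\sigma)$ for all $\sigma$, then the transition map from $v$ to $v'$ is $\tau$ in every degree.
\end{lemma}

\begin{proof}
Maxima and minima of entries of $\pi$ are additive over its layers $\lambda_{\sigma_i}$. Hence $\sum_i\tau(\lambda_{\sigma_i})=\tau(\pi)$. So the value of $p_\pi$ at $v'$ corresponds to $\tau(\pi)$. As $\tau$ is a bijection, the $p_\pi$ have distinct values at both corners, and they compute the transition map.
\end{proof}

Passing between two valuations by means of standard monomials is also the idea behind the algebraic wall-crossing of Escobar and Harada~\cite{EH}.

\subsection{Electrical networks}

As an illustration, we show that in the setting of~\cite{HKP} our promotion is the usual one. Let $n\geq2$, and let $X=\mathcal X_n$ be the Zariski closure of the space of circular planar electrical networks with $n$ boundary nodes. We use the following facts.

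The variety $X$ is the Lagrangian Grassmannian $\mathrm{LG}(n-1,2n-2)$~\cite{BGKT,CGS}, so $-K_X=\mathcal O(n)$. The \dfn{grove coordinates} $L_\sigma$, indexed by noncrossing perfect matchings $\sigma$ of $[2n]$, form a basis in degree one. The degree $m$ part of the coordinate ring has dimension $\#\PP^m(\delta_{n-1})$, where $\delta_{n-1}$ is the staircase poset~\cite{GLX}. In terms of the medial graph of a network, each crossing has two smoothings, and the ratio of their weights is a conductance. Then $L_\sigma$ is the total weight of the loop-free smoothings that connect the $2n$ endpoints according to $\sigma$.

A network is \dfn{well-connected} if all its $L_\sigma$ are positive. Fix a reduced well-connected network. Its $d=\binom n2$ conductances give a birational map $\varphi\colon\Gm^d\dashrightarrow X$, which is injective on $\R^d_{>0}$. Every well-connected network can be brought to the fixed one by subtraction-free local moves~\cite{CGV,CIM,KW}. Planar duality gives an automorphism $c$ of order dividing $2n$ that preserves $X_{>0}$. We normalize it so that $cL_\sigma=L_{\sigma^-}$, where $\sigma^-$ is obtained by lowering all labels by one modulo $2n$.

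Lam~\cite{Lam} embeds the closure of $X_{>0}$ in the totally nonnegative part of $\mathrm{Gr}(n-1,2n)$, in such a way that $X_{>0}$ is the preimage of the top cell. So some cyclically consecutive Pl\"ucker coordinate vanishes at each boundary point. By Lam's formula~\cite[Theorem~5.10]{Lam}, these coordinates restrict to the $L_\sigma$ for the $n$ matchings whose chords are all parallel. Taking $F$ to be the product of these $n$ grove coordinates in Lemma~\ref{lem:chart}, we see that $X$ is a positive variety and that $c$ is a symmetry.

Let $\mathcal I=(\emptyset=I_0\subset I_1\subset\dots\subset I_{2n}=[2n])$ be a maximal chain of cyclic intervals. Let $h_j(\sigma)$ be the number of chords of $\sigma$ with exactly one end in $I_j$. Then $\sigma\mapsto(h_j(\sigma))_j$ is a bijection from noncrossing matchings to Dyck paths, and hence to $\PP^1(\delta_{n-1})$. Put $N_j:=\min(j,2n-j)$. We label the cells of the staircase by pairs $(j,k)$ with $1\leq k\leq\lfloor N_j/2\rfloor$, so that $(j,k)$ lies below the path exactly when $k\leq\lfloor h_j/2\rfloor$.

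\begin{lemma}\label{lem:gates}
For each chain $\mathcal I$, there is a Hibi corner with this labeling.
\end{lemma}

\begin{proof}
Choose positive reals $\omega_{j,k}$, increasing in $k$ and linearly independent over $\Q$. Draw disjoint arcs in the disk such that the $j$th arc separates $I_j$ from its complement. Along the $j$th arc place a \emph{gate} with $N_j$ strand ends on each side. It consists of $\lfloor N_j/2\rfloor$ crossings side by side, together with one uncrossed strand if $N_j$ is odd. At the $k$th crossing, give weight $t^{\omega_{j,k}}$ to the \emph{open} smoothing, which lets two strands through the arc, and weight $1$ to the \emph{closed} one. Each region cut out by the gates contains one of the $2n$ endpoints and has an even number of strand ends in total. Fill it with the medial graph of a well-connected network with all weights $1$.

We claim that, as $t\to0$, the coordinate $L_\sigma$ of the resulting network has order
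\[
e(\sigma):=\sum_j\ \sum_{k\leq\lfloor h_j(\sigma)/2\rfloor}\omega_{j,k}.
\]
A smoothing that gives $\sigma$ sends at least $h_j(\sigma)$ strands through the $j$th gate, so it has at least $\lfloor h_j(\sigma)/2\rfloor$ open crossings there. Thus the order is at least $e(\sigma)$. Conversely, open exactly the first $\lfloor h_j(\sigma)/2\rfloor$ crossings of each gate, and draw $\sigma$ through the openings. Each closed crossing leaves a cap on two adjacent strand ends of each neighboring region. We absorb these caps one at a time, by making a neighboring strand detour through the cap. This prescribes a noncrossing matching in each region, which is realized by a loop-free smoothing of that region. The claim follows.

Now transform this network into the fixed reduced one. The moves are subtraction-free, so each resulting conductance is asymptotic to a positive constant times a real power of $t$. Let $v$ be the monomial valuation in the conductances that has these exponents as its weights. Each $L_\sigma$ is a polynomial in the conductances with positive coefficients, so $v(L_\sigma)=\mathrm{const}+e(\sigma)$. Each of the $d$ numbers $\omega_{j,k}$ is a difference $e(\sigma)-e(\sigma')$. Hence the $d$ weights of $v$ are linearly independent over $\Q$, and $v$ is a Hibi corner.
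\end{proof}

\begin{prop}\label{prop:electrical}
Let $v$ be a Hibi corner for the chain $I_j=[1,j]$. Then for every $m$, the map $\Prom_c$ is promotion on $\PP^m(\delta_{n-1})$, that is, the product of the toggles along the diagonals $j=1,2,\dots,2n-1$ in that order.
\end{prop}

\begin{proof}
For $0\leq i\leq2n-1$, let $\mathcal I^i$ be the chain with $I_j=[2,j+1]$ for $j\leq i$ and $I_j=[1,j]$ for $j>i$. The corner $v$ belongs to $\mathcal I^0$, and the corner $s\mapsto v(cs)$ belongs to $\mathcal I^{2n-1}$. Choose Hibi corners for the other chains by Lemma~\ref{lem:gates}.

The chains $\mathcal I^{i-1}$ and $\mathcal I^i$ differ only in the order in which they add the points $1$ and $i+1$ to the interval $[2,i]$. If $\sigma$ does not match these two points with each other, then the corresponding two steps of the Dyck path are exchanged. If it does, then $[2,i]$ is matched within itself, and the heights in positions $i-1,i,i+1$ are $0,1,0$ for both chains. In either case the path changes by the toggles along the $i$th diagonal. Now apply Lemma~\ref{lem:toggle} and compose the transition maps.
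\end{proof}

So Theorem~\ref{thm:main} supplies, in every degree, the permuted basis that is the hypothesis of the character computation in~\cite[Lemma~4.5]{HKP}. Only the combinatorics of degree one was needed to identify the permutation.

\section{Future directions} \label{sec:future}

\subsection{Other posets}
We have not shown that every poset in Hopkins's survey~\cite{Hopkins} comes from a positive variety. For shifted staircases, the multidimensional cube recurrence of Henriques and Speyer~\cite{HS} suggests a positive structure on the orthogonal Grassmannian. For the chains of $V$'s we know of no candidate.

\subsection{Positivity away from the corners}
Our basis elements are positive near the corners of $X_{>0}$, but our argument says nothing about their signs elsewhere. It would be interesting to know when they can be chosen positive on all of $X_{>0}$, or with nonnegative structure constants, as theta functions on cluster varieties can.

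\subsection{Promotion and mirror symmetry}
For the Grassmannian, promotion is the tropicalization of a symmetry of the mirror variety~\cite{ShenWeng}. We expect the same of $\Prom_g$ whenever a mirror exists. This would identify the permutation in Theorem~\ref{thm:main} without the help of Hibi corners.

\end{document}
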